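\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\epsilon{\varepsilon}
\newcommand{\gbip}{\mathcal G^{\mathrm{bip}}_{\Delta,\lambda}}
\newcommand{\Sat}{\operatorname{Sat}}
\newcommand{\Con}{\operatorname{Con}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Sf}{S_{\mathrm{far}}}
\newcommand{\calX}{\mathcal X}

\title{Algorithms for general spin systems on bipartite expanders\\ at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A spin system assigns a weight to every labelling of the vertices of a graph by $q$ spins. On bipartite expanders, approximate counting and sampling algorithms are known for general spin systems at low temperature. For the hard-core model they are known at all fugacities, provided that the expansion is polynomially large in the degree.

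We show that a constant spectral ratio suffices for the entire phase diagram of a general spin system. For every $q\times q$ matrix of interaction energies there is a constant $c>0$ such that, on $\Delta$-regular bipartite graphs with second eigenvalue at most $c\Delta$, there is an FPRAS and a polynomial-time sampler at every temperature and for all external fields. The constant does not depend on the degree, the temperature or the fields, and critical points are included. The same holds for vertex-weighted homomorphisms to any fixed graph. The proof represents the spin system as a repulsive gas of particles and polymers, and shows that a suitably constrained birth--death chain for this gas mixes rapidly.
\end{abstract}

\section{Introduction}

Many counting problems in combinatorics and statistical physics ask for the partition function of a spin system. This paper gives algorithms for general spin systems on bipartite expanders that work at every temperature and for every choice of external fields.

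A $q$-spin system consists of a non-zero matrix $H\in\mathbb R_{\geq0}^{q\times q}$ and external fields $f=(f^0,f^1)$, where $f^0,f^1\in\mathbb R_{>0}^q$. We do not require $H$ to be symmetric. On a bipartite graph $G=(V^0,V^1,E)$, a configuration $\sigma:V^0\cup V^1\to[q]$ has weight
\[
w(\sigma)=\prod_{u\in V^0}f^0_{\sigma(u)}\prod_{v\in V^1}f^1_{\sigma(v)}\prod_{uv\in E,\ u\in V^0}H_{\sigma(u),\sigma(v)}.
\]
The partition function is $Z=\sum_\sigma w(\sigma)$, and the Gibbs distribution is $\mu=w/Z$. Already for the hard-core model, approximating $Z$ on bounded-degree bipartite graphs is \#BIS-hard throughout the non-uniqueness region~\cite{Cai}. This has led to the study of expanders. We write $\gbip$ for the class of $\Delta$-regular bipartite graphs whose second largest adjacency eigenvalue is at most $\lambda$.

Jenssen, Keevash, and Perkins~\cite{JKP}, building on~\cite{HPR}, used polymer models to treat three particular systems on expanders at low temperature. Galanis, Goldberg, and Stewart~\cite{GGS} extended this to general systems. Suppose that the fields are absorbed into $H$, that the largest entry of $H$ is $1$, and that all smaller entries are at most $\delta$. Their algorithm applies when
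\[
\frac\Delta\lambda\geq\frac{100q^2\log(q\Delta)}{1-\delta}\qquad\text{and}\qquad\Delta\geq\Big(\frac{10q\log(q\Delta)}{1-\delta}\Big)^4.
\]
For a given degree these conditions confine the temperature and the fields to a region far from the phase transition. Later low-temperature results for particular models include~\cite{JPP,GKSW,Narang}.

Recent work has closed the remaining gap in special cases. On \emph{random} regular bipartite graphs there are algorithms for the hard-core model~\cite{KOT,GS} and for the antiferromagnetic Ising and Potts models~\cite{LY,LLY}. On \emph{arbitrary} expanders, the closest result is that of Narang and Perkins~\cite{NP}, who treat the hard-core model at all fugacities when $\lambda=O((\Delta^2/\log\Delta)^{1/3})$. We obtain such a result for general spin systems, and we only need $\lambda\leq c\Delta$. The constant $c$ depends on $q$ and on the following parameter.

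\begin{definition}\label{def:kappa}
Consider a $2\times2$ submatrix of $H$, and let $x$ and $y$ be the products along its two diagonals. If $x\neq y$, its \emph{strength} is $\min\{1,|\log(x/y)|\}$, taken to be $1$ when $xy=0$. Let $\beta(H)$ be the largest strength, and let $\kappa(H)$ be the smallest strength divided by the largest. If $H$ has rank one, set $\beta(H)=0$ and $\kappa(H)=1$.\qed
\end{definition}

Rescaling rows and columns changes neither parameter. The parameter $\beta(H)$ plays the role of the inverse temperature, whereas $\kappa(H)$ stays bounded away from zero as the temperature varies. We study the following problem.

\begin{description}\setlength{\itemsep}{0pt}
\item[Parameters:] A spin system $(H,f)$, an integer $\Delta\geq3$ and a real $\lambda>0$.
\item[Name:] $\textsc{Spin}_{H,f,\Delta,\lambda}$.
\item[Input:] A graph $G\in\gbip$, with $n=|V^0|=|V^1|$.
\item[Output:] The partition function $Z$.
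\end{description}

An $\epsilon$-approximation to $Z$ is a number between $(1-\epsilon)Z$ and $(1+\epsilon)Z$. An $\epsilon$-sample from $\mu$ is a random configuration whose law is within total variation distance $\epsilon$ of $\mu$. An FPRAS returns an $\epsilon$-approximation with probability at least $3/4$, and an \emph{efficient sampler} returns an $\epsilon$-sample, both in time $\mathrm{poly}(n,1/\epsilon)$. Our main result is the following.

\begin{theorem}\label{thm:main}
For every integer $q\geq2$ and every $\kappa\in(0,1]$ there is a constant $c>0$ such that the following holds. Let $(H,f)$ be any $q$-spin system with $\kappa(H)\geq\kappa$, let $\Delta\geq3$, and let $\lambda\leq c\Delta$. Then there is an FPRAS for $\textsc{Spin}_{H,f,\Delta,\lambda}$ and an efficient sampler for $\mu$ on $\gbip$.
\end{theorem}

The theorem makes no assumption on the number of phases or on their stability. In particular, it applies at critical points and at points of phase coexistence.

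\begin{corollary}\label{cor:main}
For each of the following families there is a constant $c>0$ such that every matrix $H$ in the family, with arbitrary external fields, has an FPRAS and an efficient sampler on $\gbip$ whenever $\lambda\leq c\Delta$.
\begin{enumerate}[(i)]
\item The matrices $H_{a,b}=\exp(-U_{a,b}/T)$ for all temperatures $T>0$, where $U\in\mathbb R^{q\times q}$ is fixed.
\item All non-zero $q\times q$ matrices with entries in $\{0,1\}$.
\item All non-zero non-negative $2\times2$ matrices.
\end{enumerate}
For all sufficiently large $\Delta$, a random $\Delta$-regular bipartite graph satisfies the eigenvalue condition with probability $1-o(1)$.
\end{corollary}
\begin{proof}
In (i), $\kappa(H)$ is at least the ratio between the smallest and the largest non-zero value of $|U_{a,b}+U_{a',b'}-U_{a,b'}-U_{a',b}|$, whatever $T$ is. In (ii) and (iii), $\kappa(H)=1$. The second eigenvalue of the random graph is at most $2\sqrt\Delta$ with probability $1-o(1)$, by~\cite{BDH}.
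\end{proof}

Part (i) includes the ferromagnetic and antiferromagnetic Potts models. Part (ii) includes weighted colourings and the Widom--Rowlinson model. We have not optimised $c$, and we do not know whether its dependence on $\kappa$ is necessary. The degree of the polynomial in our running time depends on $q$, $\kappa$ and $\Delta$, so the near-quadratic algorithm of~\cite{GGS} is faster where it applies.

\subsection{Proof Outline}

When $\beta(H)\lambda$ is small, the interaction has small operator norm apart from the contribution of the trivial eigenvectors of $G$. Section~\ref{sec:weak} treats this case by adapting methods developed for the Ising model in~\cite{BB,KLR}.

Otherwise $\beta(H)\Delta$ is large, although it may be just a constant. As in~\cite{GGS}, typical configurations are then close to a biclique of $H$. Since the fields are arbitrary, the phase can be decided by spins whose density is of order $1/\Delta$. In Section~\ref{sec:ground} we identify the ground states at this resolution. We use fingerprints and containers, which go back to Kleitman and Winston~\cite{KW} and Sapozhenko~\cite{Sap}, and were applied algorithmically in~\cite{JPP}.

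There are two obstacles to a standard polymer expansion around a ground state. First, some spins are compatible with the ground state and interact only with each other. Their interaction need not be weak enough for a convergent expansion. We keep such spins as free \emph{particles}. Secondly, the spins which conflict with the ground state are suppressed only by a constant factor, so their connected components in $G^2$ can be large. In Section~\ref{sec:polymer} we group them into \emph{polymers} using random links, in the spirit of Fortuin and Kasteleyn~\cite{FK}. The link probabilities are chosen to cancel all attractive interactions. The result is a repulsive gas in which polymers are rare.

In Section~\ref{sec:sampling} we sample from this gas with a birth--death chain. The chain is analysed with the Bochner identity of~\cite{BCDP,KKO}; see~\cite{CCCYZ,GJMPPS} for the resulting mixing criterion and its use for the hard-core model. Following~\cite{KOT} we fix the numbers of particles, and following~\cite{NP} we cancel the trivial eigenvalue with a quadratic tilt. With several kinds of particles, such a tilt can make the birth rates too large. We prevent this by also imposing upper bounds on the particle numbers. Section~\ref{sec:final} combines the ground states and proves Theorem~\ref{thm:main}.

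\section{Preliminaries}\label{sec:prelim}

Let $V=V^0\cup V^1$. We regard the spins used on the two sides as disjoint sets $Q_0$ and $Q_1$, let $Q=Q_0\cup Q_1$, and write $H(a,b)=H(b,a)$ for $a\in Q_0$ and $b\in Q_1$. Since $G$ is regular, we can absorb the fields by multiplying $H(a,b)$ by $(f^0_af^1_b)^{1/\Delta}$. We then rescale so that the largest entry is $1$, and delete zero rows and columns. From now on there are no fields, $|Q_i|\leq q$ and $Z\geq1$. We write $\beta=\beta(H)$. If $\beta<1$ then all entries are positive, since a zero entry would lie in a submatrix of strength $1$.

We assume that $n$ is sufficiently large and that $\epsilon\geq e^{-c'n}$, for any fixed $c'>0$ that we need. Otherwise exhaustive enumeration takes time $\mathrm{poly}(n,1/\epsilon)$. Real parameters are treated as constants that are available to the required precision.

\subsection{Bipartite Expander Graphs}

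Let $A$ be the adjacency matrix of $G\in\gbip$. For $S\subseteq V$, let $d_S(v)$ be the number of neighbours of $v$ in $S$. The only property of $G$ that we use is that
\begin{equation}\label{eq:spectral}
\text{the matrix }(A_{uv}-\Delta/n)_{u\in V^0,\,v\in V^1}\text{ has operator norm at most }\lambda.
\end{equation}
The trace of $A^2$ gives $n\Delta\leq\Delta^2+(n-1)\lambda^2$. Hence $\gbip$ is finite when $\lambda<1$, and we assume that $\lambda\geq1$.

\subsection{Counting by Slices}

We call a non-negative weight function \emph{tractable} if there is an FPRAS for its total weight and an efficient sampler for the corresponding distribution. We use the standard annealing reduction~\cite{JS}. Suppose that we can sample from each of polynomially many weight functions, and that consecutive functions have computable pointwise ratios lying between two positive constants. Then the ratio of the first and last total weights has an FPRAS.

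\begin{lemma}\label{lem:slices}
Let $W$ be a weight function, and let $Y$ be a computable statistic with at most $N=\mathrm{poly}(n)$ values. Let $\nu_1,\dots,\nu_N$ be tractable weight functions such that, on each set $\{Y=y\}$, each $\nu_j$ is a known constant multiple of $W$. Suppose that every value $y$ with probability at least $\epsilon/N$ under $W$ has probability at least $\epsilon/N^2$ under some $\nu_j$. Then we can obtain an $O(\epsilon)$-approximation to the total weight of $W$, with probability at least $3/4$, and an $O(\epsilon)$-sample, in time $\mathrm{poly}(n,1/\epsilon)$.
\end{lemma}
\begin{proof}
Draw $\mathrm{poly}(N,1/\epsilon)$ samples from each $\nu_j$. Keep $y$ if its frequency is at least $\epsilon/(2N^2)$ for some $j$. By Chernoff bounds, with probability at least $1-\epsilon$, all frequencies above this threshold have relative error at most $\epsilon$, and all values with $W$-probability at least $\epsilon/N$ are kept. The other values have total probability at most $\epsilon$. For a kept value $y$, the frequency and the total weight of $\nu_j$ give an estimate of $W(Y=y)$. To count, add these estimates. To sample, choose $y$ in proportion to its estimate and draw from $\nu_j$ until $Y=y$.
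\end{proof}

\section{Weak interactions}\label{sec:weak}

\begin{theorem}\label{thm:weak}
If $\beta\lambda\leq1/(4q)$, then $w$ is tractable on $\gbip$.
\end{theorem}
\begin{proof}
Since $\beta<1$, after a rescaling of rows and columns we have $H(a,b)=e^{U(a,b)}$ with $|U(a,b)|\leq\beta$; to see this, make one row and one column equal to $1$. Let $Y(\sigma)\in\mathbb Z^Q$ list the number of vertices with each spin. Write $w=w_0e^{\Psi(Y)}$, where
\[
\Psi(Y)=\frac\Delta n\sum_{a\in Q_0,\,b\in Q_1}U(a,b)Y_aY_b.
\]
For $h\in\mathbb R^Q$, let $\nu_h=w_0e^{\langle h,Y\rangle}$.

We first show that $\nu_h$ is tractable and that $\Var(Y_a)\leq2n$ under $\nu_h$. Let $\one_\sigma$ be the indicator vector of the pairs $(v,\sigma(v))$. Then $\nu_h(\sigma)=\exp(\frac12\one_\sigma^TJ\one_\sigma+\langle g,\one_\sigma\rangle)$ for some vector $g$, where $J$ is symmetric with off-diagonal block $(A_{uv}-\Delta/n)U(a,b)$. By~\eqref{eq:spectral}, $\|J\|\leq q\beta\lambda\leq1/4$. Let $S=(J+I/4)^{1/2}$, and give the pair $(\sigma,\phi)$ a density proportional to
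\[
\exp\big(-\tfrac12|\phi|^2+\langle g+S\phi,\one_\sigma\rangle\big).
\]
Since $|\one_\sigma|^2=2n$, the marginal of $\sigma$ is proportional to $\nu_h$. Given $\phi$, the spins are independent, and the covariance matrix $\Sigma$ of $\one_\sigma$ satisfies $\Sigma\preceq I$. The marginal density of $\phi$ is $e^{-F}$ with $\nabla^2F=I-S\Sigma S$, so $I/2\preceq\nabla^2F\preceq I$. Any such density can be sampled within total variation distance $\epsilon$ in time polynomial in the dimension and $1/\epsilon$~\cite{Dal}. This gives a sampler for $\nu_h$. Scaling $J$ down to zero in $n$ steps gives an FPRAS by annealing. Such a density also satisfies $\Var(u)\leq2\E|\nabla u|^2$ for all smooth $u$~\cite{BL}. For $u=\E[Y_a\mid\phi]$ we have $|\nabla u|^2\leq n/2$. Together with $\Var(Y_a\mid\phi)\leq n$, this gives $\Var(Y_a)\leq2n$.

Now fix a value $y$ of $Y$, and let $\Lambda(h)$ be the logarithm of the total weight of $\nu_h$. Choose $h\in[-\Delta,\Delta]^Q$ to maximise $\langle h,y\rangle-\Lambda(h)$, and let $\bar y$ be the mean of $Y$ under $\nu_h$. By optimality, $h_a=\Delta\operatorname{sign}(y_a-\bar y_a)$ whenever $y_a\neq\bar y_a$. The partial derivatives of $\Psi$ are at most $\Delta$ in absolute value between $y$ and $\bar y$, so
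\[
\langle h,y-\bar y\rangle=\Delta\|y-\bar y\|_1\geq\Psi(y)-\Psi(\bar y).
\]
The variance bound gives $\E\Psi(Y)\geq\Psi(\bar y)-O(1)$. By Jensen's inequality,
\[
\log Z\geq\Lambda(h)+\Psi(\bar y)-\langle h,\bar y\rangle-O(1)\geq\Lambda(h)+\Psi(y)-\langle h,y\rangle-O(1).
\]
The probability of $Y=y$ under $\nu_h$ is $\mu(Y=y)Ze^{\langle h,y\rangle-\Psi(y)-\Lambda(h)}$, which is therefore $\Omega(\mu(Y=y))$. Rounding $h$ to a grid of mesh $1/n$ changes this probability by a constant factor. Lemma~\ref{lem:slices}, applied to the grid points, finishes the proof.
\end{proof}

\section{Ground states for strong interactions}\label{sec:ground}

Fix the following constants, which depend only on $q$:
\[
M=q^{6q^2},\qquad\eta=\frac1{64q^3M},\qquad R=7q\log(1/\eta).
\]
The rest of the paper is devoted mainly to the following result.

\begin{theorem}\label{thm:strong}
For every $\tau\in(0,1]$ there is $L_0=L_0(q,\tau)$ such that $w$ is tractable on $\gbip$ whenever some $t\in(0,1]$ satisfies the following conditions.
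\begin{enumerate}[(i)]
\item Every entry of $H$ is either at least $e^{-t}$ (\emph{light}) or at most $e^{-Rt}$ (\emph{heavy}).
\item Every $2\times2$ submatrix with four light entries has rank one.
\item $t\geq\tau\beta$, \ $t\Delta\geq L_0$ \ and \ $\Delta/\lambda\geq L_0$.
\end{enumerate}
\end{theorem}

We assume these conditions, and set $L=t\Delta$ and $k=\lceil1/t\rceil$, so that $1\leq tk\leq2$. The letter $C$ denotes constants that depend only on $q$ and $\tau$. We will choose a constant $X$ that is large in terms of $q$ and $\tau$, and then choose $L_0$ large in terms of $X$. We write $\xi=X/L$.

\subsection{Bicliques}

We say that $a$ is light or heavy \emph{to} $b$ according to the entry $H(a,b)$. A \emph{biclique} is a set $B=B_0\cup B_1$, with $\emptyset\neq B_i\subseteq Q_i$, such that all entries on $B_0\times B_1$ are light. Let
\[
z(B)=\sum_{a\in B_0,\,b\in B_1}H(a,b)^\Delta,\qquad z^*=\max_Bz(B),\qquad D(B)=1-z(B)/z^*.
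\]
Then $1\leq z^*\leq q^2$. By (ii), the configurations that use only spins of $B$ have total weight $z(B)^n$, so $Z\geq(z^*)^n$.

A \emph{base} is a pair $(a_0,a_1)\in Q_0\times Q_1$ with $m:=H(a_0,a_1)^\Delta\geq1/M$. It is light because $L$ is large. Given a base, a spin $a\in Q_i$ is \emph{near} if it is light to $a_{1-i}$, and \emph{far} otherwise. Let $\zeta_a=H(a,a_{1-i})^\Delta/m$ if this is positive, and $\zeta_a=1$ otherwise. Let $B$ be a biclique containing the base. Writing $\zeta(B_i)=\sum_{a\in B_i}\zeta_a\geq1$, define
\[
K(a,b)=\frac{H(a,b)}{(m\zeta_a\zeta_b)^{1/\Delta}},\qquad p_a=\frac{\zeta_a}{\zeta(B_i)}\ \ (a\in Q_i),\qquad\theta_a=\sum_{b\in B:\ b\text{ heavy to }a}p_b.
\]
We have $p_a\leq\zeta_a\leq M$ and $z(B)=m\,\zeta(B_0)\zeta(B_1)$. Moreover,
\begin{equation}\label{eq:gauge}
w(\sigma)=z(B)^n\prod_{v\in V}p_{\sigma(v)}\prod_{uv\in E}K(\sigma(u),\sigma(v)).
\end{equation}

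\begin{lemma}\label{lem:gauge}
\begin{enumerate}[(a)]
\item If $a,b$ are near, then $K(a,b)=1$ when they are light and $K(a,b)\leq e^{-Rt/2}$ when they are heavy. If $\beta<1$, then $|\log K(a,b)|\leq\beta$ for all $a,b$.
\item If $a$ is far, then $\theta_a\geq1/(qM)$.
\item If $a\notin B$ is near, then $\zeta_a\leq q^2M(\theta_a+D(B))$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $a\in Q_0$ and $b\in Q_1$ we have $K(a,b)=H(a,b)H(a_0,a_1)/(H(a,a_1)H(a_0,b))$ whenever the denominator is positive. This gives (a), since $R-2\geq R/2$. Part (b) holds because $p_{a_i}\geq1/(qM)$. For (c), let $a\in Q_0$, and let $B_1'\ni a_1$ consist of the spins of $B_1$ that are light to $a$. The biclique $B_0\cup\{a\}\cup B_1'$ has value $(1-\theta_a)z(B)+m\zeta_a\zeta(B_1')\leq z^*$. Hence $m\zeta_a\leq z^*(\theta_a+D(B))$.
\end{proof}

\subsection{Fingerprints}

For $S\subseteq V$, let $\phi_S(v)=\min\{1,d_S(v)/k\}$ and $N(S)=\sum_v\phi_S(v)$. Both functions are monotone and subadditive in $S$. They arise as follows. Let $v\in V^i$, and let sets $S_a$ be given for some spins $a\in Q_{1-i}$. Suppose that numbers $e(b)\in[0,1]$ satisfy $e(b)\leq\exp(-t\,d_{S_a}(v))$ whenever $b$ is heavy to $a$. For each $a$, we have $\sum_{b\in B_i}p_be(b)\leq1-\theta_a\phi_{S_a}(v)/2$. Averaging over $a$ gives
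\begin{equation}\label{eq:gain}
\sum_{b\in B_i}p_be(b)\leq1-\frac1{2q}\sum_a\theta_a\phi_{S_a}(v).
\end{equation}

\begin{definition}
For $F\subseteq V^i$, let $\Sat(F)=\{v:d_F(v)\geq k\}$. The \emph{container} $\Con(F)$ consists of $F$ and all vertices of $V^i$ with fewer than $\eta\Delta$ neighbours outside $\Sat(F)$. We call $F$ a \emph{fingerprint} if it can be built from $\emptyset$ by repeatedly adding a vertex that is outside the current container. It is \emph{saturating} if $|\Sat(F)|>(1-2\eta)n$.\qed
\end{definition}

Containers grow with $F$. By a greedy choice, every $S\subseteq V^i$ contains a fingerprint $F$ with $S\subseteq\Con(F)$. Let $\epsilon_0=\lambda^2/(\eta\Delta)^2+2/(\eta L)$. This is as small as we wish when $L_0$ is large.

\begin{lemma}\label{lem:finger}
Every fingerprint $F$ satisfies $N(F)\geq\eta L|F|/2$. If $F$ is not saturating, and in particular if $N(F)\leq n/2$, then $|\Con(F)|\leq\epsilon_0N(F)$.
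\end{lemma}
\begin{proof}
Each added vertex increases $N$ by at least $\eta\Delta/k\geq\eta L/2$. Let $T=\Sat(F)$, so $|T|\leq N(F)$. If $F$ is not saturating, every $u\in\Con(F)\setminus F$ has $d_T(u)-\Delta|T|/n\geq\eta\Delta$. By~\eqref{eq:spectral}, there are at most $\lambda^2|T|/(\eta\Delta)^2$ such vertices. Finally, $|F|\leq2N(F)/(\eta L)$.
\end{proof}

\subsection{Ground states}

\begin{definition}\label{def:ground}
A \emph{ground state} is a biclique $B$ such that $D(B)\leq3q\xi$ and every spin of $B$ contributes at least a fraction $\xi$ of the sum $z(B)$. A \emph{defect spin} for $B$ is a spin that is heavy to some spin of $B$. A partial configuration is \emph{admissible} if, on each side, its set $S$ of vertices with defect spins has $N(S)\leq n/2$. Let $\Omega_B$ be the set of admissible configurations.\qed
\end{definition}

\begin{lemma}\label{lem:ground}
The union of the sets $\Omega_B$ over all ground states has $\mu$-probability $1-e^{-\Omega(n)}$.
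\end{lemma}
\begin{proof}
Configurations with $w(\sigma)<q^{-3n}$ have total weight at most $q^{-n}$, and we discard them. We first associate a biclique with each remaining $\sigma$. Let $S_a=\sigma^{-1}(a)$, and choose a fingerprint $F_a\subseteq S_a$ with $S_a\subseteq\Con(F_a)$. Let $a_i$ be a most frequent spin on $V^i$. By~\eqref{eq:spectral}, at least $\Delta n/q^2-\lambda n\geq\Delta n/(2q^2)$ edges join $S_{a_0}$ to $S_{a_1}$. Hence $m^{n/(2q^2)}\geq q^{-3n}$, and $(a_0,a_1)$ is a base.

Let $P$ consist of $a_0$, $a_1$ and all spins $a$ for which $F_a$ is saturating. All spins of $P$ are near. Indeed, if $a\in P$ were heavy to $a_i$, then at least $n/q-2\eta n\geq n/(2q)$ vertices of $S_{a_i}$ would each have $k$ heavy edges, giving $w(\sigma)\leq e^{-Rn/(2q)}<q^{-3n}$. Let $B$ consist of the spins of $P$ that are heavy to no spin of $P$. This is a biclique containing the base. Write $D=D(B)$. Every $a\in P\setminus B$ has $\theta_a=0$ and is heavy to some $b\in P\setminus B$, for which $F_b$ is saturating. We claim that
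\begin{equation}\label{eq:moment}
\sum_\sigma w(\sigma)\exp\Big(\frac{Dn}2+\frac1{4q}\sum_{a\notin P}\theta_aN(S_a)\Big)\leq Ze^{Cn/L}.
\end{equation}
There are boundedly many choices for the base and for $P$, so we fix them.

\emph{Summing over the spins of $B$.} Let $\Sf$ be the set of vertices with far spins, and let $s_v=d_{\Sf}(v)/\Delta$, so that $\sum_vs_v=|\Sf|$. Let $e_v(a)=e^{-Rtj/4}$, where $j$ is the number of neighbours of $v$ whose spins are heavy to $a$. An edge with near spins $a,b$ has weight at most $(m\zeta_a\zeta_b)^{1/\Delta}$, and any other edge has weight at most $(mM)^{1/\Delta}$. For a heavy edge both bounds improve by a factor $e^{-Rt/2}$. Since $\zeta^{1-s}\leq\zeta+s$, we obtain
\[
w(\sigma)\leq m^nM^{|\Sf|}\prod_{v\notin\Sf}(\zeta_{\sigma(v)}+s_v)\,e_v(\sigma(v)).
\]
Fix the sets $S_a$ for $a\notin B$, and sum over the spins of the other vertices using~\eqref{eq:gain}. At a vertex whose spin is fixed, inserting the corresponding factor $\exp(-\frac1{2q}\sum_a\theta_a\phi_{S_a}(v))$ costs at most $2$. The total weight is therefore at most
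\begin{equation}\label{eq:master}
z(B)^nC^{|\Sf|}\exp\Big(-\frac1{2q}\sum_{a\notin P}\theta_aN(S_a)\Big)\prod_{\text{near }a\notin B}\ \prod_{v\in S_a}2(\zeta_a+s_v)\,\bar e_v(a).
\end{equation}
Here $\bar e_v(a)=\eta$ if $v\in\Sat(F_b)$ for some $b\in P\setminus B$ that is heavy to $a$, and $\bar e_v(a)=1$ otherwise; we used that $e^{-Rtk/4}\leq\eta$. Half of the exponent in~\eqref{eq:master} pays for the sum in the exponent of~\eqref{eq:moment}. This leaves at least a factor $\exp(-\theta_aN(F_a)/(4q))$ for each $a\notin P$.

\emph{Summing over the other near spins.} Fix the sets $S_a$ for far $a$, and the fingerprints $F_a$ for near $a\notin B$. We sum over each $S_a\setminus F_a$, using Lemma~\ref{lem:gauge}(c) and writing $C_1=q^2M$.
\begin{itemize}
\item If $a\in P\setminus B$, then $\sum_v\bar e_v(a)\leq3\eta n$. The sum is at most $\exp(6\eta C_1Dn+2|\Sf|)$.
\item If $a\notin P$, then $S_a\subseteq\Con(F_a)$. The sum is at most $\exp(2C_1\epsilon_0(\theta_aN(F_a)+Dn)+2|\Sf|)$, by Lemma~\ref{lem:finger}. We may assume that $\epsilon_0\leq\eta$. The term in $\theta_a$ then uses at most half of the remaining factor for $a$. What is left is at most $e^{-c_1\theta_aL|F_a|}$, where $c_1=\eta/(16q)$.
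\end{itemize}
Next we sum over $F_a$. Since $|F_a|\leq2n/(\eta L)$ and $\theta e^{-c_1\theta L}\leq C/L$, in both cases the sum is at most
\[
\eta^{-2n/(\eta L)}\prod_v\Big(1+2\eta(\zeta_a+s_v)e^{-c_1\theta_aL}\Big)\leq\exp\big(2\eta C_1Dn+Cn/L+2|\Sf|\big).
\]
As $16q\eta C_1=1/4$, the near spins together contribute at most $\exp(Dn/4+Cn/L+C|\Sf|)$.

\emph{Summing over the far spins.} Each far spin $a$ lies outside $P$. By Lemmas~\ref{lem:gauge}(b) and~\ref{lem:finger}, it contributes at most
\[
\sum_{F}C^{|F|}\exp\Big(C\epsilon_0N(F)-\frac{N(F)}{4q^2M}\Big)\leq\big(1+Ce^{-L/C}\big)^n\leq e^{n/L},
\]
where the sum is over fingerprints. Since $z(B)^n\leq Ze^{-Dn}$, this proves~\eqref{eq:moment}.

By Markov's inequality, with probability $1-e^{-\Omega(n)}$ we have $D\leq C/L$ and $\theta_aN(S_a)\leq Cn/L$ for all $a\notin P$. Let $B'=\{a\in B:p_a\geq\xi\}$. For large $X$ we have $D\leq\xi$, so $z(B')\geq(1-q\xi)^2(1-\xi)z^*$ and $B'$ is a ground state. A defect spin $a$ for $B'$ lies outside $P$ and has $\theta_a\geq\xi$. Hence $N(S_a)\leq Cn/X\leq n/(2q)$. By subadditivity, $\sigma\in\Omega_{B'}$.
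\end{proof}

\section{A polymer model with random links}\label{sec:polymer}

Fix a ground state $B$. As its base, take a pair in $B_0\times B_1$ with the largest entry, so that $m\geq1/(2q^2)$. Every defect spin has $\theta_a\geq\xi$. There are at most $2q$ values $\theta_a$, so we can choose $\theta_0\in[X^{-2q-2},X^{-2}]$ such that none of them lies in $(\theta_0,X\theta_0)$. We divide the spins into four classes.
\begin{itemize}
\item The \emph{bulk} spins are the spins of $B$.
\item The \emph{sparse} spins are those outside $B$ that are not defect spins.
\item The \emph{mild} spins are the defect spins with $\theta_a\leq\theta_0$.
\item The \emph{severe} spins are the defect spins with $\theta_a\geq X\theta_0$.
\end{itemize}
We use the same words for vertices that carry these spins. All far spins are severe, by Lemma~\ref{lem:gauge}(b). The same lemma gives $1-\beta\leq K(a,b)\leq1$ when neither $a$ nor $b$ is severe, and
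\begin{equation}\label{eq:activities}
p_a\leq C\xi\quad\text{for sparse }a,\qquad\qquad p_a\leq C\theta_a\quad\text{for mild }a.
\end{equation}

\subsection{Atoms}

Consider an edge $e$ with $j(e)\geq1$ severe endpoints. We split its factor $K_e$ in~\eqref{eq:gauge} into an \emph{inactive} part $(1-\beta)^{j(e)}$ and an \emph{active} part $K_e-(1-\beta)^{j(e)}$. By Lemma~\ref{lem:gauge}(a),
\begin{equation}\label{eq:active}
0\leq K_e-(1-\beta)^{j(e)}\leq3\beta K_e.
\end{equation}

\begin{definition}
A \emph{cluster} $x$ is a connected subgraph of $G$, whose edges are called active, together with a spin on each of its vertices. We require that some vertex is severe and that every active edge has a severe endpoint. Its weight is
\[
\alpha(x)=(1-\beta)^{i(x)}\prod_{v\in x}p_{\sigma(v)}\prod_{e\text{ active}}\big(K_e-(1-\beta)^{j(e)}\big),
\]
where $i(x)$ counts the pairs consisting of a severe vertex of $x$ and an incident edge of $G$ that is not active, and $0^0=1$. A \emph{singleton} is one vertex with a mild or sparse spin $a$, and has weight $\alpha=p_a$. An \emph{atom} is a cluster or a singleton. The \emph{size} $|x|$ of an atom is its number of mild vertices plus $\theta_0$ times its number of other vertices. Sizes of sets of atoms are defined additively.\qed
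\end{definition}

Let $\calX$ be a set of vertex-disjoint atoms, with vertex set $U$ and spins $\sigma$. Let $U'$ be the set of vertices of $U$ that are not severe. For $v\in V^i\setminus U$, put
\begin{equation}\label{eq:vacuum}
g_v=\sum_{b\in B_i}p_b\prod_{u\in U':\ uv\in E}K(\sigma(u),b).
\end{equation}
Only mild vertices $u$ contribute factors different from $1$, so $1/2\leq1-q\theta_0\leq g_v\leq1$. Define
\[
\alpha(\calX)=\prod_{x\in\calX}\alpha(x)\prod_{uv\in E:\ u,v\in U'}K(\sigma(u),\sigma(v))\prod_{v\notin U}g_v.
\]
We write $\alpha(\{x\})$ with braces when this weight is meant for a single atom. To \emph{complete} $\calX$, give each $v\notin U$ an independent bulk spin, chosen in proportion to the terms of~\eqref{eq:vacuum}.

Expand~\eqref{eq:gauge} into active and inactive parts. Each term determines a set of atoms: the clusters are the components of the active edges that contain a severe vertex, and the singletons are the remaining mild and sparse vertices. It follows that choosing $\calX$ with weight $z(B)^n\alpha(\calX)$ and completing it produces each configuration $\sigma$ with weight exactly $w(\sigma)$.

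\subsection{Particles and polymers}

Let $\vartheta_a=\theta_a$ if $a$ is mild, and $\vartheta_a=0$ otherwise. For a vertex $u$ with spin $a$ and a vertex $v$ with spin $b$, define
\[
J=3\beta(\vartheta_a+\vartheta_b)A_{uv}+3\beta^2\min\{\vartheta_a,\vartheta_b\}(A^2)_{uv},\qquad I=\one[u=v]+\beta A_{uv}+2J.
\]
We extend $J$ and $I$ to pairs of atoms, or of sets of atoms, by summing over pairs of vertices. Since $\beta\Delta\leq CL$, for all $u,a,b$ we have
\begin{equation}\label{eq:row}
\sum_vI\big((u,a),(v,b)\big)\leq CL(1+\vartheta_bL).
\end{equation}

Given $\calX$, \emph{link} each pair of atoms $x,x'$ independently with probability $1-e^{-J(x,x')}$. We call the connected components \emph{pieces}. A piece that consists of one sparse singleton is a \emph{particle}, and every other piece is a \emph{polymer}. The resulting weight of a set $\Gamma$ of vertex-disjoint pieces is
\[
W(\Gamma)=\alpha\Big(\bigcup_{\gamma\in\Gamma}\gamma\Big)\prod_{\gamma\in\Gamma}\Pr[\text{the links on }\gamma\text{ connect it}]\prod_{\{\gamma,\gamma'\}\subseteq\Gamma}e^{-J(\gamma,\gamma')}.
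\]
We set $W(\Gamma)=0$ if two pieces share a vertex, and write $W(\gamma)$ for $W(\{\gamma\})$. Note that $W(\emptyset)=1$ and that the support of $W$ is closed under taking subsets. The next lemma shows that the links have removed all attraction.

\begin{lemma}\label{lem:repulsion}
Let $\gamma,\gamma'\notin\Gamma$ be distinct pieces with $W(\Gamma+\gamma),W(\Gamma+\gamma')>0$. Then
\[
1-I(\gamma,\gamma')\leq\frac{W(\Gamma+\gamma+\gamma')\,W(\Gamma)}{W(\Gamma+\gamma)\,W(\Gamma+\gamma')}\leq1.
\]
For particles $(u,a)$ and $(v,b)$ with $u\neq v$, the ratio is $K(a,b)$ if $uv\in E$, and $1$ otherwise. Moreover, $W(\Gamma+\gamma)\leq W(\Gamma)W(\gamma)$ for all $\Gamma$ and $\gamma\notin\Gamma$.
\end{lemma}
\begin{proof}
The ratio is zero if $\gamma$ and $\gamma'$ share a vertex, so suppose that they do not. It is then the product of $e^{-J(\gamma,\gamma')}$, of a factor in $[1-\beta,1]$ for each edge between the two pieces, and of the corresponding ratio for $\prod_{v\notin U}g_v$. The last product makes sense for any partial configuration. By telescoping, it suffices to show that its ratio lies in $[1-J,e^J]$ when we add two vertices $u,u'$, with spins $a,a'$, to an arbitrary partial configuration.

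At a vertex $v\notin U$, let $\E_v$ denote expectation when $b$ is chosen in proportion to the terms of~\eqref{eq:vacuum}. Each $b$ has probability at most $2p_b$. Let $K_a=K(a,b)$ if $a$ is mild, and $K_a=1$ otherwise. Then $0\leq1-K_a\leq\beta$ and $\E_v(1-K_a)\leq2\beta\vartheta_a$. If $uu'\in E$, the ratio is
\[
\frac1{\E_{u'}K_a\cdot\E_uK_{a'}}\in\big[1,e^{3\beta(\vartheta_a+\vartheta_{a'})}\big].
\]
Otherwise it is the product of $\E_v(K_aK_{a'})/(\E_vK_a\,\E_vK_{a'})$ over the common neighbours $v\notin U$ of $u$ and $u'$. The covariance of $K_a$ and $K_{a'}$ is at most $2\beta^2\min\{\vartheta_a,\vartheta_{a'}\}$ in absolute value, and both means are at least $0.9$. Each factor therefore differs from $1$ by at most $3\beta^2\min\{\vartheta_a,\vartheta_{a'}\}$. This proves the two inequalities.

For two particles $J=0$, which gives the second assertion. The third follows from the upper bound by removing the pieces of $\Gamma$ one at a time.
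\end{proof}

\subsection{The weight of clusters}

We bound sums over connected objects by exploring them with yes/no questions.

\begin{lemma}\label{lem:questions}
Suppose that a procedure asks finitely many yes/no questions. Each question has a non-negative number attached, called its \emph{odds}, and both the question and its odds are determined by the earlier answers. Give a complete sequence of answers the value
\[
\Big(\prod_{\text{questions answered yes}}\mathrm{odds}\Big)\exp\Big(-\sum_{\text{all questions asked}}\mathrm{odds}\Big).
\]
Then the values sum to at most $1$. The values of the sequences that contain a yes sum to at most the total odds of the questions in the all-no sequence.
\end{lemma}
\begin{proof}
Answer a question with odds $o$ by yes with probability $o/(1+o)$. The probability of each sequence is at least its value.
\end{proof}

\begin{lemma}\label{lem:clusters}
Let $c_2=\eta\theta_0/8$. For each vertex $v_0$, the sum of $\alpha(x)e^{3|x|}$ over the admissible clusters $x$ containing $v_0$ is at most $2e^{-c_2L}$.
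\end{lemma}
\begin{proof}
Let $S\subseteq V$, and let $E'$ be a set of edges that each meet $S$. We first show that the clusters with severe set $S$, in which all edges of $E'$ are active, satisfy
\begin{equation}\label{eq:cluster}
\sum_x\alpha(x)e^{3|x|}\leq C^{|S|}(C\beta)^{|E'|}e^{-\theta_0N(S)}.
\end{equation}
Fix the spins on $S$ and drop the requirement that $x$ is connected. The sum then factorises over the edges inside $S$ and the vertices outside $S$. An edge $e$ inside $S$ contributes $K_e$, or at most $3\beta K_e$ if $e\in E'$, by~\eqref{eq:active}.

Consider $v\notin S$ that meets no edge of $E'$. Let $d=d_S(v)$, let $\pi=\min\{1,3\beta d\}\leq C\phi_S(v)$, and let $h(b)=\prod_{u\in S:\,uv\in E}K(\sigma(u),b)$. If $v\notin x$, it contributes $(1-\beta)^d$. If $v\in x$ has spin $b$, it contributes $p_b(h(b)-(1-\beta)^d)\leq\pi p_bh(b)$, times a size factor that is $e^3$ for mild $b$ and $e^{3\theta_0}$ otherwise. The bulk values $p_b$ on its side sum to $1$, so the total contribution of $v$ is at most
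\begin{equation}\label{eq:vertex}
(1+4\theta_0\pi)\sum_{b\text{ bulk}}p_bh(b)+e^3\pi\sum_{b\text{ sparse or mild}}p_bh(b).
\end{equation}
If instead $v$ meets $j\geq1$ edges of $E'$, it contributes at most $e^3(3\beta)^j\sum_{b\text{ not severe}}p_bh(b)$.

All these bounds are linear in each factor $K_e$. Write $K$ in terms of $H$. The powers of $\zeta_{\sigma(u)}$ for $u\in S$ cancel against $p_{\sigma(u)}\leq\zeta_{\sigma(u)}$, and the powers of $m$ contribute at most $M^{|S|}$. After taking out these factors, the edges inside $S$ have weight at most $1$. The term $p_bh(b)$ becomes
\[
p_b\zeta_b^{-d/\Delta}\prod_{u\in S:\ uv\in E}H(\sigma(u),b)\leq p_b\prod_{u\in S:\ uv\in E}H(\sigma(u),b)+\frac d\Delta.
\]
By~\eqref{eq:gain} and~\eqref{eq:activities}, and since $\xi\leq\theta_0$, the expression~\eqref{eq:vertex} becomes at most
\[
1-\Big(\frac{X\theta_0}{2q}-C\theta_0\Big)\phi_S(v)+\frac{Cd}\Delta\leq\exp\Big(-\theta_0\phi_S(v)+\frac{Cd}\Delta\Big).
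\]
A vertex that meets $j\geq1$ edges of $E'$ contributes at most $(C\beta)^j$. Inserting the factor $e^{-\theta_0\phi_S(v)}$ at these vertices and at the vertices of $S$ costs a constant each. Since $\sum_vd_S(v)=\Delta|S|$, we obtain~\eqref{eq:cluster}.

We now explore an admissible cluster $x\ni v_0$, maintaining one fingerprint on each side. To \emph{accept} a vertex, mark it as seen. If it is severe, also add it to the fingerprint on its side. Then, for each vertex that has newly entered the container, ask whether it is an unseen severe vertex of $x$, and mark it as seen if so. These container questions have odds $1$. Every seen vertex $u$ is \emph{examined} once. This means that we ask two questions about each neighbour $v$ of $u$.
\begin{itemize}
\item Is $uv$ active, and is $v$ an unseen severe vertex? If so, accept $v$.
\item Is $uv$ active, and is $v$ an unseen non-severe vertex with an active edge to an unseen severe vertex? If so, accept $v$ and examine it immediately.
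\end{itemize}
These questions have odds $C\beta e^{-c_2L}$, with $C$ as in~\eqref{eq:cluster}. We start by accepting and examining $v_0$, and treat separately the two cases in which $v_0$ is or is not severe.

Every active edge has a severe endpoint, so the exploration sees the whole severe set $S$. An unseen severe vertex lies outside the current container, so the two sets that we build are indeed fingerprints. Let $F$ be their union, and let $E'$ be the set of edges at which a vertex was accepted. The answers determine $S$ and $E'$. Each accepted non-severe vertex is followed by an accepted severe vertex, so $|E'|+1\leq2|F|$.

By admissibility and Lemma~\ref{lem:finger}, the two containers have at most $\epsilon_0N(F)$ vertices in total, and they contain $S$. At most $2|S|$ vertices are examined, and for large $L$ the neighbour questions at each of them have total odds at most $1$. Thus $C^{|S|}\exp(\sum\mathrm{odds})\leq e^{C\epsilon_0N(F)}\leq e^{\theta_0N(F)/2}$. Also $\theta_0N(F)/2\geq2c_2L|F|\geq c_2L(|E'|+1)$. Hence the right-hand side of~\eqref{eq:cluster} is at most $e^{-c_2L}$ times the value of the answer sequence. Lemma~\ref{lem:questions} completes the proof.
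\end{proof}

\subsection{The weight of polymers}

Let $\psi=e^{-\sqrt X}$. For large $X$, this is smaller than any fixed power of $1/X$, and hence of $\theta_0$.

\begin{lemma}\label{lem:polymers}
For every vertex $v$ and spin $a$, the admissible polymers that give spin $a$ to $v$ satisfy
\[
\sum_\gamma W(\gamma)e^{|\gamma|}\leq\frac{\psi}{L(1+\vartheta_aL)}.
\]
\end{lemma}
\begin{proof}
All atoms in this proof are admissible. Let $c_3=\eta/(8q)$. Define $\bar\alpha(x)=\alpha(x)e^{3|x|}$, multiplied by $e^{-c_3\theta_aL}$ if $x$ is a mild singleton with spin $a$. Mild spins have $\theta_aL\geq X$. By~\eqref{eq:activities} and Lemma~\ref{lem:clusters}, the atoms that give spin $a$ to $v$, other than sparse singletons, satisfy
\begin{equation}\label{eq:atoms}
\sum_x\bar\alpha(x)\leq\frac{\psi^2}{L(1+\vartheta_aL)}.
\end{equation}
We claim that every atom $x$ satisfies
\begin{equation}\label{eq:children}
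\sum_{x'}J(x,x')\bar\alpha(x')\leq|x|.
\end{equation}
By~\eqref{eq:row} and~\eqref{eq:atoms}, the atoms $x'$ other than sparse singletons contribute at most $C\psi^2\leq\theta_0/2$ per vertex of $x$. Sparse singletons contribute only at the mild vertices of $x$, and at most $C\xi\beta\Delta\theta_0\leq CX\theta_0\leq1/2$ at each. This proves~\eqref{eq:children}. If $x$ is itself a sparse singleton, the sum is at most $C\psi^2$.

Let $\gamma$ be an admissible polymer, and let $S_a$ be the vertex set of its singletons with mild spin $a$. We bound each $g_v$ by~\eqref{eq:gain}. Inserting the same exponential factor at a vertex of $\gamma$ costs at most $e^{\theta_0/2}$. Therefore
\begin{equation}\label{eq:polyweight}
\alpha(\gamma)\leq e^{|\gamma|}\prod_{x\in\gamma}\alpha(x)\cdot\exp\Big(-\frac1{2q}\sum_{a\text{ mild}}\theta_aN(S_a)\Big).
\end{equation}

Given a connected set of links on $\gamma$ and an atom $x_0\in\gamma$, we explore $\gamma$, maintaining a fingerprint $F_a\subseteq S_a$ for each mild spin $a$. To \emph{accept} an atom, mark it as seen. If it is a mild singleton $(u,a)$, also add $u$ to $F_a$. Then, for each vertex $u'$ that has newly entered $\Con(F_a)$, ask whether $(u',a)$ is an unseen singleton of $\gamma$, and mark it as seen if so. This question has odds $e^3p_a$. We start by accepting $x_0$. For each seen atom $x$ in turn, and for every possible atom $x'$, we ask whether $x'$ is an unseen atom of $\gamma$ that is linked to $x$, and we accept it if so. This question has odds $J(x,x')\bar\alpha(x')$.

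The exploration sees all of $\gamma$, so the answers determine $\gamma$. The probability that the links produce a given sequence of answers is at most the product of $J(x,x')$ over the link questions answered yes. By~\eqref{eq:children}, \eqref{eq:activities} and Lemma~\ref{lem:finger}, the total odds of all questions are at most
\[
|\gamma|+\sum_ae^3p_a\epsilon_0N(F_a)\leq|\gamma|+\frac1{4q}\sum_a\theta_aN(F_a).
\]
We use half of the exponent in the last factor of~\eqref{eq:polyweight} to pay for the last sum. The other half gives a factor $e^{-c_3\theta_aL}$ for each vertex of $F_a$, that is, for each accepted mild singleton. It follows that the contribution of an answer sequence to $W(\gamma)e^{|\gamma|}$ is at most $\bar\alpha(x_0)$ times its value. By Lemma~\ref{lem:questions},
\[
\sum_{\gamma\ni x_0}W(\gamma)e^{|\gamma|}\leq\bar\alpha(x_0).
\]
If $x_0$ is a sparse singleton, then a polymer containing it has another atom, so some answer is yes. The second part of Lemma~\ref{lem:questions} improves the bound to $C\psi^2\bar\alpha(x_0)\leq CX\psi^2/L$. Summing over the atoms $x_0$ that give spin $a$ to $v$, and using~\eqref{eq:atoms}, proves the lemma.
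\end{proof}

\section{Sampling from the polymer model}\label{sec:sampling}

Let $\ell=\log(n/\epsilon)$. Let $W_B$ be the restriction of $W$ to sets consisting of particles and of admissible polymers of size at most $\ell$. Such a polymer has at most $\ell/\theta_0$ vertices, and its vertex set is connected in $G^2$ if its weight is positive. There are therefore $\mathrm{poly}(n,1/\epsilon)$ relevant pieces. We can list them and compute $W_B$ in polynomial time. By Lemma~\ref{lem:polymers} and~\eqref{eq:activities}, $\sum_\gamma W(\gamma)=O(n)$ over these pieces.

We use the following form of the Bochner argument of~\cite{BCDP,KKO}, and include the proof for completeness. Let $\nu$ be a distribution on finite sets whose support is closed under taking subsets. Its \emph{birth--death chain} deletes each element at rate $1$, and adds $\gamma\notin\Gamma$ at rate $r_\gamma=\nu(\Gamma+\gamma)/\nu(\Gamma)$. Put $r_{\gamma\gamma'}=\nu(\Gamma+\gamma+\gamma')/\nu(\Gamma)$ for distinct $\gamma,\gamma'\notin\Gamma$. In all other cases $r_\gamma$ and $r_{\gamma\gamma'}$ are zero.

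\begin{lemma}\label{lem:bochner}
Suppose that, for every $\Gamma$ in the support of $\nu$ and all real numbers $u_\gamma$,
\begin{equation}\label{eq:bochner}
\sum_{\gamma,\gamma'}(r_\gamma r_{\gamma'}-r_{\gamma\gamma'})u_\gamma u_{\gamma'}\geq-\frac12\sum_\gamma r_\gamma u_\gamma^2.
\end{equation}
Then the birth--death chain has spectral gap at least $1/2$.
\end{lemma}
\begin{proof}
For a function $\varphi$, let $u_\gamma(\Gamma)=\varphi(\Gamma+\gamma)-\varphi(\Gamma)$ and $u_{\gamma\gamma'}(\Gamma)=u_\gamma(\Gamma+\gamma')-u_\gamma(\Gamma)$. The generator is $\mathcal L\varphi=\mathsf b-\mathsf d$, where $\mathsf b=\sum_\gamma r_\gamma u_\gamma$ and $\mathsf d=\sum_{\gamma\in\Gamma}u_\gamma(\Gamma-\gamma)$. The Dirichlet form is $\mathcal E(\varphi)=\E\sum_\gamma r_\gamma u_\gamma^2$. The identity $\E\sum_{\gamma\in\Gamma}g(\Gamma-\gamma,\gamma)=\E\sum_\gamma r_\gamma g(\Gamma,\gamma)$ gives
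\[
\E(\mathsf{bd})=\E\sum_{\gamma,\gamma'}r_{\gamma\gamma'}u_\gamma(u_{\gamma'}+u_{\gamma\gamma'}),\qquad
\E\mathsf d^2=\mathcal E(\varphi)+\E\sum_{\gamma,\gamma'}r_{\gamma\gamma'}(u_\gamma+u_{\gamma\gamma'})(u_{\gamma'}+u_{\gamma\gamma'}).
\]
Therefore
\[
\E(\mathcal L\varphi)^2=\mathcal E(\varphi)+\E\sum_{\gamma,\gamma'}(r_\gamma r_{\gamma'}-r_{\gamma\gamma'})u_\gamma u_{\gamma'}+\E\sum_{\gamma,\gamma'}r_{\gamma\gamma'}u_{\gamma\gamma'}^2\geq\frac12\mathcal E(\varphi).
\]
The chain is reversible and irreducible. Applying this inequality to its eigenfunctions proves the lemma.
\end{proof}

For each sparse spin $a$, let $Y_a(\Gamma)$ be the number of particles in $\Gamma$ with spin $a$. For sparse spins $a\in Q_0$ and $b\in Q_1$, let $j_{ab}=1-K(a,b)\in[0,\beta]$. For a vector $y$ of integers between $0$ and $n$, define
\[
\nu_y(\Gamma)=W_B(\Gamma)\,\one[Y\leq y]\;e^{-\|y-Y\|_1}\prod_{a,b}\Big(1+\frac{\Delta j_{ab}}n\Big)^{(y_a-Y_a)(y_b-Y_b)},
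\]
where $Y\leq y$ is meant coordinatewise.

\begin{lemma}\label{lem:gap}
The birth--death chain of $\nu_y$ has spectral gap at least $1/2$, and $\nu_y$ is tractable.
\end{lemma}
\begin{proof}
Since $Y\leq y$, adding a particle cannot increase the last product. By Lemma~\ref{lem:repulsion}, $r_\gamma\leq eW(\gamma)$ for every piece. In particular, $r_\gamma\leq C\xi$ for particles. Fix $\Gamma$, and consider only pieces with $r_\gamma>0$. Let $\Theta(\gamma,\gamma')=1-r_{\gamma\gamma'}/(r_\gamma r_{\gamma'})$, so that the left-hand side of~\eqref{eq:bochner} is $\sum r_\gamma r_{\gamma'}\Theta(\gamma,\gamma')u_\gamma u_{\gamma'}$.

We first consider pairs of particles $(u,a)$ and $(v,b)$. On these pairs, $\Theta$ is the sum of three matrices.
\begin{itemize}
\item The first has entry $1$ if the particles are equal, or if $a=b$ and $Y_a=y_a-1$. It is block diagonal with all-ones blocks, so it is positive semidefinite.
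\item The second has entry $1$ if $u=v$ and $a\neq b$. Its norm is at most $q$.
\item The third is supported on pairs from opposite sides, where its entry is
\[
1-(1-j_{ab}A_{uv})\Big(1+\frac{\Delta j_{ab}}n\Big)=j_{ab}\Big(A_{uv}-\frac\Delta n\Big)+\frac{\Delta j_{ab}^2}nA_{uv}.
\]
By~\eqref{eq:spectral}, its norm is at most $q\beta\lambda+q\Delta^2/n$.
\end{itemize}
These pairs therefore contribute at least $-C\xi(1+\beta\lambda)\sum r_\gamma u_\gamma^2$. Since $\xi(1+\beta\lambda)\leq CX(1/L+\lambda/\Delta)$, this is at least $-\frac14\sum r_\gamma u_\gamma^2$.

For pairs that involve a polymer, Lemma~\ref{lem:repulsion} gives $0\leq\Theta\leq I$. Let $n_\gamma$ be the number of vertices of $\gamma$. Put $\omega(\gamma)=1$ for particles and $\omega(\gamma)=X^2n_\gamma$ for polymers. Using $n_{\gamma'}\leq e^{|\gamma'|}/\theta_0$, Lemma~\ref{lem:polymers} and~\eqref{eq:row}, we obtain for every piece $\gamma$ that
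\[
\sum_{\gamma'\text{ polymer}}r_{\gamma'}I(\gamma,\gamma')\omega(\gamma')\leq\frac{CX^2\psi}{\theta_0}n_\gamma\leq\frac{\omega(\gamma)}8.
\]
For every polymer $\gamma$ we also have
\[
\sum_{\gamma'\text{ particle}}r_{\gamma'}I(\gamma,\gamma')\leq C\xi Ln_\gamma\leq\frac{\omega(\gamma)}8.
\]
Now use $2|u_\gamma u_{\gamma'}|\leq u_\gamma^2\,\omega(\gamma')/\omega(\gamma)+u_{\gamma'}^2\,\omega(\gamma)/\omega(\gamma')$. It shows that the pairs involving a polymer also contribute at least $-\frac14\sum r_\gamma u_\gamma^2$. This proves~\eqref{eq:bochner}, and hence the bound on the gap.

The empty set has probability at least $\prod_\gamma(1+eW(\gamma))^{-1}=e^{-O(n)}$. Started there, the chain reaches total variation distance $\epsilon'$ in time $O(n+\log(1/\epsilon'))$. Its total jump rate is $O(n)$, so it gives an efficient sampler.

The argument used only upper bounds on the birth rates. It therefore remains valid when $\nu_y(\Gamma)$ is multiplied by $s^{|\Gamma|}$ for $s\in(0,1]$, where $|\Gamma|\leq2n$ is the number of pieces. We decrease $s$ by factors of $1-1/n$ until $s\leq\epsilon'/n^2$. The total weight is then within a factor $1+O(\epsilon'/n)$ of the known quantity $\nu_y(\emptyset)$. Annealing gives an FPRAS.
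\end{proof}

The quadratic tilt in $\nu_y$ can be exponentially large when $Y$ is far below $y$. The next lemma uses the spectral gap to show that such states nevertheless do not dominate.

\begin{lemma}\label{lem:corner}
Let $i_0=\lfloor n/\Delta\rfloor$. Suppose that $Y=y$ has probability $\pi\geq8ne^{-3i_0/4}$ under $W_B$. Then it has probability at least $\pi/2$ under $\nu_y$.
\end{lemma}
\begin{proof}
Normalise $\nu_y$ to be a probability distribution. Let $T_i$ be the set of $\Gamma$ with $Y\leq y$ and $\|y-Y\|_1=i$, and let $T=T_0\cup\dots\cup T_{i_0}$. On $T_i$ with $i\leq i_0$, the last product in $\nu_y$ is at most $e^{\Delta i^2/(4n)}\leq e^{i/4}$. Therefore
\[
\nu_y(T)\leq\nu_y(T_0)/\pi,\qquad\nu_y(T_{i_0})\leq e^{-3i_0/4}\nu_y(T_0)/\pi.
\]
The chain leaves $T$ only from $T_{i_0}$, by deleting a particle, and it does so at rate at most $2n$. The spectral gap gives $\nu_y(T)(1-\nu_y(T))\leq4n\,\nu_y(T_{i_0})\leq\nu_y(T)/2$. Hence $\nu_y(T)\geq1/2$, and so $\nu_y(T_0)\geq\pi/2$.
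\end{proof}

On each set $\{Y=y'\}$, the function $\nu_y$ is a known multiple of $W_B$. Lemmas~\ref{lem:slices}, \ref{lem:gap} and~\ref{lem:corner} therefore give the following.

\begin{corollary}\label{cor:gas}
For every ground state $B$, the weight function $W_B$ is tractable.
\end{corollary}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:final}

We first combine the results of Sections~\ref{sec:ground}--\ref{sec:sampling}, and then show that every spin system is covered by Theorem~\ref{thm:weak} or Theorem~\ref{thm:strong}.

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Let $B$ be a ground state. Choose $\Gamma$ with weight $z(B)^nW_B(\Gamma)$ and complete its set of atoms. Let $w_B(\sigma)$ be the weight with which this produces $\sigma$. Then $w_B\leq w$, and $w_B$ is tractable by Corollary~\ref{cor:gas}.

Suppose that we allowed admissible polymers of all sizes. Every $\sigma\in\Omega_B$ would then be produced with its full weight $w(\sigma)$, since all of its pieces are admissible. The total weight would still be at most $Z$. By Lemma~\ref{lem:repulsion}, a given polymer $\gamma$ would be present with probability at most $W(\gamma)$. By Lemma~\ref{lem:polymers}, some polymer would have size greater than $\ell$ with probability at most $2nq\psi e^{-\ell}\leq\epsilon$. Consequently,
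\[
\sum_{\sigma\in\Omega_B}\big(w(\sigma)-w_B(\sigma)\big)\leq\epsilon Z.
\]

The sets $\Omega_B$ may overlap. We correct for this by the method of Karp and Luby~\cite{KL}, as is done for polymer models in~\cite{Narang}. Order the at most $4^q$ ground states, and assign $\sigma$ to the first $B$ with $\sigma\in\Omega_B$. Let $w'(\sigma)=w_B(\sigma)$ for this $B$, and let $w'(\sigma)=0$ if there is none. By Lemma~\ref{lem:ground},
\[
\sum_\sigma|w(\sigma)-w'(\sigma)|\leq(4^q+1)\epsilon Z.
\]
Choose $B$ in proportion to the estimated total weight of $w_B$, draw $\sigma$ from $w_B$, and accept if $\sigma$ is assigned to $B$. Membership of $\Omega_B$ can be tested in polynomial time. Each $w_B$ has total weight at most $Z$, so for small $\epsilon$ the acceptance probability is at least $4^{-q}/2$. An accepted configuration is an $O(\epsilon)$-sample from $\mu$. Multiplying the sum of the estimated total weights by an estimate of the acceptance probability gives an $O(\epsilon)$-approximation to $Z$. Rescaling $\epsilon$ completes the proof.
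\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Normalise $H$ as in Section~\ref{sec:prelim}; this changes neither $\beta$ nor $\kappa(H)$. Let
\[
\tau=\frac{\kappa}{3R^{q^2}},\qquad c=\frac{\tau}{4q\,L_0(q,\tau)}.
\]
If $\beta\lambda\leq1/(4q)$, then Theorem~\ref{thm:weak} applies. Suppose otherwise, and let $t_j=\kappa\beta/(3R^j)$ for $j=1,\dots,q^2$. The intervals $(t_j,Rt_j)$ are disjoint, and the numbers $-\log H(a,b)$ take at most $q^2-1$ non-zero values. So one of the intervals, say $(t,Rt)$, contains none of these values. This is condition~(i) of Theorem~\ref{thm:strong}.

In a $2\times2$ submatrix with four light entries, the logarithms of the two diagonal products differ by at most $2t<\kappa\beta$. Every submatrix of rank two has strength at least $\kappa\beta$, so condition~(ii) holds. Finally, $t\geq\tau\beta$, $\Delta/\lambda\geq1/c\geq L_0$, and
\[
t\Delta\geq\tau\beta\Delta\geq\frac{\tau\Delta}{4q\lambda}\geq L_0.
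\]
Thus condition~(iii) holds, and Theorem~\ref{thm:strong} applies.
\end{proof}

\end{document}
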